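# Sharpness, continuity and box crossing for Cox percolation without positive association

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Cox percolation on the Poisson–Delaunay and Poisson–Voronoi street systems has a sharp and continuous phase transition, and satisfies box-crossing estimates at criticality. Sharpness answers a question of Hirsch, Jahnel and Muirhead. The results hold for a general class of random environments, with sharpness in every dimension. They also cover Bernoulli bond percolation on the Delaunay and Voronoi graphs, and the independent thinning of any symmetric block-factor percolation on $\mathbb Z^2$. We assume neither positive association nor weak disorder. The main tool is a concentration inequality for quenched probabilities that is uniform in the scale and replaces the FKG inequality.

## 1. Introduction

### 1.1 The model

Let $d\ge2$, let $|x|$ be the sup norm, and let $\Lambda_r=[-r,r]^d$. A *grain* is a nonempty compact convex subset of $\mathbb R^d$. Write $[W]$ for the set of grains meeting $W\subset\mathbb R^d$.

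An *environment* is a random measure $\mu$ on grains that is a measurable, $\mathbb Z^d$-equivariant function of an iid family $Y=(Y_z)_{z\in\mathbb Z^d}$ and satisfies $\mathbb E\,\mu([\Lambda_1])^2<\infty$. Given $Y$, let $\eta$ be a Poisson process of grains with intensity $\lambda\mu$. The union $O$ of its grains is *occupied*, and the complement of $O$ is *vacant*. We write $\mathbf P$ for the quenched law (given $Y$) and $\mathbb P$ for the annealed law. Let $W\leftrightarrow W'$ mean that a path in $O$ joins $W$ to $W'$, and set
$$\theta_n(\lambda)=\mathbb P(\Lambda_1\leftrightarrow\partial\Lambda_n),\qquad \theta=\lim_n\theta_n,\qquad \lambda_c=\inf\{\lambda:\theta(\lambda)>0\}.$$

We call an environment *admissible* if it is of one of two types.

* **Finite range.** There is a constant $L$ such that grains have diameter at most $L$, $\mu([\Lambda_1])\le L$, and the restriction of $\mu$ to $[\Lambda_1]$ is a function of $(Y_z)_{|z|\le L}$.
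* **Shielded.** This is defined in Section 2. It allows unbounded range and unbounded intensity. Roughly, except with probability $e^{-r^\gamma}$, an annulus of radius $r$ screens its inside from its outside, and can be cut or connected at quenched cost $e^{-Cr^\kappa}$, where $\kappa<\gamma$.

### 1.2 Results

Let $\mathcal N$ be the union of the edges of the Delaunay tessellation, or of the Voronoi tessellation, of a homogeneous Poisson process in $\mathbb R^d$. Fix $\varrho,b>0$.

**Theorem 1.** *The following models have shielded environments and $\lambda_c<\infty$.*

1. *For $d=2$: discs of radius $\varrho$ whose centres have intensity $\lambda$ per unit length of $\mathcal N$.*
2. *For $d=2$: Bernoulli bond percolation on $\mathcal N$, that is, $\mu=\sum_e\delta_e$ and $p=1-e^{-\lambda}$.*
3. *For $d\geq2$: balls of radius $\varrho$ whose centres have intensity $\lambda$ per unit volume of the $b$-neighbourhood of $\mathcal N$.*

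**Theorem 2 (sharpness).** *Let $d\ge 2$ and let the environment be admissible. Then $\lambda_c>0$, and for every $\lambda<\lambda_c$ we have $\theta_n(\lambda)\le Ce^{-cn}$. If $\lambda_c<\infty$, then $\theta(\lambda)\ge c(\lambda-\lambda_c)$ on $[\lambda_c,\lambda_c+1]$.*

**Theorem 3 (the planar phase transition).** *Let $d=2$. Suppose that the environment is admissible, that its law is invariant under the symmetries of $\mathbb Z^2$, and that $\lambda_c<\infty$.*

* **(a)** *For each $\rho>0$ there is $c>0$ such that, at $\lambda_c$ and for all large $n$, the probability of an occupied left–right crossing of $[0,\rho n]\times[0,n]$ lies in $[c,1-c]$.*
* **(b)** *We have $\theta_n(\lambda_c)\le Cn^{-c}$, so $\theta(\lambda_c)=0$. The function $\theta$ is continuous.*
* **(c)** *For $\lambda>\lambda_c$, both $\theta_n-\theta$ and the probability of a vacant path from $\Lambda_1$ to $\partial\Lambda_n$ are at most $Ce^{-cn}$.*
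* **(d)** *At $\lambda_c$, the quenched probability of the crossing in (a) has variance at most $Cn^{-c}$.*

For example, let $\omega$ be any bond percolation on $\mathbb Z^2$ that is a block factor of iid variables and has a symmetric law. Its correlations may have any sign and strength. Retain each edge of $\omega$ independently with probability $p$. If $p_c<1$, then Theorem 3 applies, with $\mu=\sum_{e\in\omega}\delta_e$.

To state the main tool, take an axis-parallel rectangle $D$. Divide $\partial D$ by four distinct points into closed arcs $S,U,T,U'$, in this order. The existence of an occupied path in $D$ from $S$ to $T$ is an *occupied crossing event*. By planar duality, its complement is the existence of a vacant path in $D$ from $U$ to $U'$, which we call a *vacant crossing event*.

**Theorem 4 (a substitute for FKG).** *Fix $\lambda>0$ and $\rho\geq1$. Let $A$ be either*

* *an increasing event determined by $O$ in a bounded set, in a finite-range environment, or*
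* *an occupied crossing event in a rectangle of aspect ratio at most $\rho$, in a shielded planar environment.*

*Then, with $C$ independent of $A$,*
$$\operatorname{Var}\sqrt{1+\log\frac1{\mathbf P(A^c)}}\le C. \tag{1}$$
*Consequently, for all $m$ and $\varepsilon>0$ there is $\delta>0$ such that, for any $m$ such events,*
$$\min_i\mathbb P(A_i^c)\ge\varepsilon\quad\Longrightarrow\quad\mathbb P(A_1^c\cap\dots\cap A_m^c)\ge\delta. \tag{2}$$

**Corollary 5.** *The critical probabilities for bond percolation on the planar Poisson–Delaunay and Poisson–Voronoi graphs sum to $1$.*

### 1.3 Previous work

Hirsch, Jahnel and Cali [HJC] gave conditions for $0<\lambda_c<\infty$. Hirsch, Jahnel and Muirhead [HJM] proved sharpness for finite-range environments under additional coverage and connectivity assumptions. They asked for the Delaunay model of Theorem 1(1), noting that it would require new ideas. Henry and Mörters [HM] proved sharpness for a lattice model with finitely many iid vertex types. Theorem 2 contains both results, removes the additional assumptions and answers the question.

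The planar theory of critical percolation for dependent models [BR, Tas, ATT, KT] relies on positive association. So does Baldasso's recent criterion for the absence of critical percolation [Ba]. Without positive association, the closest results are the following.

* Beffara and Gayet [BG] proved box crossing for small perturbations of positively associated models.
* Muirhead, Rivera and Vanneuville [MRV] located the phase transition of planar Gaussian fields.
* Klausen and Kravitz [KK] proved non-coexistence in the half-plane.

The recent proofs of $\theta(p_c)=0$ on $\mathbb Z^d$ use the Kozma–Nitzan inequality [KN, Jo], which is not available for the annealed laws considered here. To my knowledge, Theorems 3 and 4 are new already for finite-range environments, and Corollary 5 is new.

Several ideas below are borrowed. The scheme of Section 4 is that of [DRT1, DRT2], and the comparison of environment influences with pivotal intensities appears in [HJM]. The Efron–Stein inequality was applied to quenched crossing probabilities in [AGMT]. Section 6 adapts the induction on scales of [Tas] and the arm and bridge events of [KT].

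For $d\ge3$ we do not prove continuity, and we do not treat networks of zero width.

Constants $c,C$ may depend on the environment, on bounds for aspect ratios, and on $\lambda$. In Sections 3 and 4 they are locally uniform in $\lambda\in(0,\infty)$. Sections 3–7 treat shielded environments, and Section 8 gives the changes for finite range.

## 2. Shielded environments

Call a grain *possible* if it lies in the support of $\mu$.

**Definition.** An environment is *shielded* if there are $0<\kappa<\gamma$ and an integer $r_0\ge2$ with the following property. For each integer $r\ge r_0$ there are an event $\mathcal G_r$ and a radius $s\in[4r,6r]$, both determined by $(Y_z:r<|z|\le10r)$, such that $\mathbb P(\mathcal G_r^c)\le e^{-r^\gamma}$ and the following hold on $\mathcal G_r$.

* **(S1)** Every possible grain meeting $\partial\Lambda_s$ lies in $\Lambda_{7r}\setminus\Lambda_{3r}$.
* **(S2)** The restriction of $\mu$ to grains not contained in $\Lambda_{2r}$ is a function of $(Y_z)_{|z|>r}$. Its restriction to $[\Lambda_{8r}]$ is a function of $(Y_z)_{|z|\le10r}$.
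* **(S3)** $\mu([\partial\Lambda_s])\le r^\kappa$.
* **(S4)** For every $\lambda>0$, $\mathbf P(\eta\text{ contains a ring})\ge e^{-C(\lambda)r^\kappa}$.

Here a *ring* is a connected finite union of grains that lies in $\Lambda_{7r}$, meets every possible grain in $[\partial\Lambda_s]$, and whose projection on each coordinate axis contains $[-s,s]$. We write $\mathcal G_r(x)$ for the translate of $\mathcal G_r$ by $x\in\mathbb Z^d$.

**A product space.** The *root* of a grain is its lexicographically smallest point. Let $\mu_z$ be the restriction of $\mu$ to grains rooted in $z+[0,1)^d$. We construct $\eta=\sum_z\Phi(\lambda\mu_z,X_z)$. Here the $X_z$ are iid uniform variables independent of $Y$, and $\Phi$ is a measurable map such that $\Phi(\nu,X_0)$ is Poisson with intensity $\nu$. Put $Z_z=(Y_z,X_z)$.

On $\mathcal G_r(x)$, with $Q=x+\Lambda_s$, we have:

* **(L1)** The grains of $\eta$ meeting $Q$ lie in $x+\Lambda_{7r}$ and are determined by $(Z_z)_{|z-x|\le10r}$.
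* **(L2)** Changing $Y_x$ affects only grains contained in the interior of $Q$.

For (L1), these grains are rooted in unit cubes contained in $x+\Lambda_{8r}$, so (S2) applies. For (L2), $\mu_z$ can change only if $z+[0,1)^d$ meets $x+\Lambda_{2r}$. By (S1), a possible grain rooted in such a cube does not meet $\partial Q$.

**Locality.** For bounded $W$, let $\mathcal L_r(W)$ be the event that $\mathcal G_r(x)$ holds for all $x\in\mathbb Z^d$ within distance $1$ of $W$. It fails with probability at most $C(1+\operatorname{diam}W)^de^{-r^\gamma}$. On this event, all possible grains meeting $W$ lie within distance $8r$ of $W$. The event itself, and on it the restrictions of $\mu$ and $\eta$ to $[W]$, are determined by the $Z_z$ within distance $11r$ of $W$.

In the plane, let $\mathrm{Circ}(m)$ be the event that a vacant circuit in $\mathbb A_m=\{m\le|x|\le2m\}$ surrounds the origin. Put $\mathcal L(m)=\mathcal L_{\lfloor m/100\rfloor}(\mathbb A_m)$. The events $\mathrm{Circ}(m)\cap\mathcal L(m)$ are independent along $m=4^jm_0$. Hence, if $m_0$ is large in terms of $c$,
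$$\min_{0\le j<J}\mathbb P(\mathrm{Circ}(4^jm_0))\ge c\quad\Longrightarrow\quad\mathbb P\Big(\bigcup_{0\le j<J}\mathrm{Circ}(4^jm_0)\Big)\ge1-(1-c/2)^J. \tag{3}$$

## 3. Local estimates

The quenched law satisfies the Harris inequality [LP, Chapter 20], which we use freely. We first collect three bounds on quenched covariances. Part (b) is the level-one inequality (see [Tal]), and part (c) is a revealment bound in the style of [SS].

**Lemma 6.** *Fix $Y$ and an integer $r\ge1$. Let $A$ be an increasing event determined by $O$ in a bounded set, and let $G=\mathbf P(A^c)$. For $z$ in a subset of $\mathbb Z^d$, let $\chi_z\in[-1,1]$ be an increasing function of the grains contained in $B_z=z+\Lambda_{7r}$. Put $c_z=\mathbf{Cov}(1_A,\chi_z)\ge0$. Then:*

* **(a)** $\sum_zc_z\le Cr^d\lambda\,\frac{d}{d\lambda}\mathbf P(A)$.
* **(b)** $\sum_zc_z^2\le Cr^dG^2\log(1/G)$.
* **(c)** *Let $M$ be a random closed set, independent of $\eta$, such that the components of $O$ meeting $M$ determine $A$. Then*
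$$\sum_zc_z^2\le Cr^d\sup_z\mathbf P(B_z\cap M\ne\varnothing\text{ or }B_z\leftrightarrow M).$$

*Proof.* (a) Let $D_K$ denote the increment caused by adding the grain $K$. The Poisson covariance identity [LP, Chapter 20] reads
$$c_z=\lambda\int_0^1\!\!\int\mathbf E[D_K1_A\cdot P_tD_K\chi_z]\,\mu(dK)\,dt,$$
where the $P_t$ are Markov operators. We have $0\le D_K\chi_z\le2\cdot1_{K\subset B_z}$, and each grain lies in at most $(15r)^d$ boxes. Now use Russo's formula $\frac d{d\lambda}\mathbf P(A)=\int\mathbf E[D_K1_A]\,\mu(dK)$ [LP, Chapter 19].

For (b) and (c), split the indices into $(15r)^d$ classes. It then suffices to treat finitely many disjoint boxes. The variables $\bar\chi_z=\chi_z-\mathbf E\chi_z$ are then independent.

(b) Put $a_z=\mathbf E[\bar\chi_z\mid A^c]=-c_z/G$. Jensen's inequality and Hoeffding's lemma give
$$e^{\sum a_z^2}\le\mathbf E\big[e^{\sum a_z\bar\chi_z}\mid A^c\big]\le G^{-1}e^{\frac12\sum a_z^2}.$$
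Thus $\sum a_z^2\le2\log(1/G)$.

(c) Reveal $M$ and all grains not contained in any of the boxes. Then repeatedly open a box that meets $M$, or is joined to $M$ by revealed grains, and reveal its contents. This procedure determines $A$.

Let $I_z$ indicate that $B_z$ is opened, and put $\xi=\sum c_zI_z\bar\chi_z$. At every stage, the contents of unopened boxes are independent of what has been revealed. Hence $\mathbf E[1_A\xi]=\sum c_z^2$, and the terms of $\xi$ are orthogonal. This gives $\mathbf E\xi^2\le\sup_z\mathbf E I_z\cdot\sum c_z^2$. The Cauchy–Schwarz inequality finishes the proof. ∎

### The first shield around a site

Let $r_k=10^kr_0$ and $\mathcal G(z,k)=\mathcal G_{r_k}(z)$. Let $k(z)$ be the first $k$ for which $\mathcal G(z,k)$ holds. It is a.s. finite and does not depend on $Y_z$. Put $\varepsilon_0=1$ and $\varepsilon_k=\mathbb P(\mathcal G_{r_{k-1}}^c)$ for $k\geq1$.

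Call a random variable *exterior* if, on $\mathcal G(z,k)$, it is a function of $(Y_x)_{|x-z|>r_k}$. The event $\mathcal G(z,k-1)$ is independent of these coordinates. So for exterior $\xi\ge0$,
$$\mathbb E[\xi;\,k(z)=k]\le\varepsilon_k\,\mathbb E[\xi;\,\mathcal G(z,k)]. \tag{4}$$

On $\mathcal G(z,k)$, write $r=r_k$, $Q=z+\Lambda_s$ and $B=z+\Lambda_{7r}$. Let $R$ be the event that $\eta$ contains a ring around $z$, and let $E$ be the event that no grain meets $\partial Q$. Both have quenched probability at least $\pi_k:=e^{-Cr_k^\kappa}$. Since $\kappa<\gamma$,
$$\sum_k\sqrt{\varepsilon_k}\,(r_k/\pi_k)^a<\infty\qquad\text{for every }a>0. \tag{5}$$
We apply Lemma 6 with $\chi_z=1_R-1_E$. For fixed $k$, the symbol $\sum'_z$ denotes a sum over those $z$ for which $\mathcal G(z,k)$ holds.

Let $O^+=O\cup Q$, and let $O^-$ be the union of the grains disjoint from $Q$. For an increasing property $A$ of closed sets, define
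$$F=\mathbf P(O\in A),\qquad F^\pm=\mathbf P(O^\pm\in A),\qquad\Delta_{z,k}=F^+-F^-.$$
The sets $O^\pm$ agree with $O$ outside $B$, and do not depend on grains inside the interior of $Q$. Thus $F^\pm$ and $\Delta_{z,k}$ are exterior. By (L2), the occupied set remains between $O^-$ and $O^+$ when $Y_z$ is resampled.

**Lemma 7.** *Suppose that:*

* **(i)** *on $E$, we have $O\in A$ if and only if $O^-\in A$;*
* **(ii)** *$J$ is an event with $\{O^+\in A\}\cap R\subset\{O\in A\}\cup J$.*

*Then $\pi_k\Delta_{z,k}\le c_z+\mathbf P(J)$.*

*Proof.* The set $O^-$ is independent of $E$. So (i) gives
$$\mathbf P(E)(F-F^-)=-\mathbf{Cov}(1_A,1_E).$$
The Harris inequality and (ii) give $\mathbf P(R)F^+\le\mathbf P(A\cap R)+\mathbf P(J)$, that is,
$$\mathbf P(R)(F^+-F)\le\mathbf{Cov}(1_A,1_R)+\mathbf P(J).$$
Add the two displays. ∎

## 4. Proof of Theorem 2

Call $x\in r\mathbb Z^d$ good if $\mathcal G_r(x)$ holds and $x+\Lambda_r$ is vacant. By (L1), these events have a range of dependence bounded independently of $r$. Their probability is close to one if $r$ is large and then $\lambda$ is small. By [LSS], $\lambda_c>0$.

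Let $A=\{\Lambda_1\leftrightarrow\partial\Lambda_n\}$. Put $\theta_0=1$ and $\Theta_n=\sum_{j<n}\theta_j$. The OSSS inequality [OSSS], in its form for countable products [DRT2], states that for any algorithm determining $A$,
$$\theta_n(1-\theta_n)\le\sum_z\delta_z\,\mathrm{Inf}_z. \tag{6}$$
Here $\delta_z$ is the probability that $Z_z$ is queried, and $\mathrm{Inf}_z$ is the probability that resampling $Z_z$ changes $1_A$.

**Influences.** With the obvious notation, $\mathrm{Inf}_z\le\mathrm{Inf}^X_z+\mathrm{Inf}^Y_z$. Since $0\le\frac d{d\lambda}\mathbf P(A)\le\mu([\Lambda_n])$, we may differentiate under $\mathbb E$. The Poisson Poincaré inequality [LP, Chapter 18] gives
$$\sum_z\mathrm{Inf}_z^X\le2\lambda\,\mathbb E\int D_K1_A\,\mu(dK)=2\lambda\theta_n'.$$
By (L2) and (4),
$$\sum_z\mathrm{Inf}^Y_z\le\sum_z\mathbb E\Delta_{z,k(z)}\le\sum_k\varepsilon_k\,\mathbb E\sum\nolimits'_z\Delta_{z,k}. \tag{7}$$

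Fix $z,k$ such that $\mathcal G(z,k)$ holds. Suppose that $R$ occurs, with ring $\Gamma$, and that some path in $O^+$ from $\Lambda_1$ to $\partial\Lambda_n$ meets $Q$. We claim that the component of $O$ containing $\Gamma$ is not contained in the interior of $\Lambda_n$. If $Q$ is not contained in that interior, this follows from the projection property of rings. Otherwise the path leaves $Q$ for the last time through a grain meeting $\partial Q$, and that grain meets $\Gamma$. There are now two cases.

*Case 1: $Q\cap\Lambda_1=\varnothing$.* The path also enters $Q$ through a grain meeting $\Gamma$, so $A$ holds. Thus condition (ii) of Lemma 7 holds with $J=\varnothing$. Condition (i) holds because, on $E$, an occupied path from $\Lambda_1$ cannot enter $Q$. Hence $\pi_k\Delta_{z,k}\le c_z$.

*Case 2: $Q\cap\Lambda_1\neq\varnothing$.* Then $|z|\le7r$. Say that the component of $\Gamma$ has a point with first coordinate at least $n$. By the projection property, $\Gamma$ has a point $y$ with $y_1\le1$. Choose $x\in\mathbb Z^d$ with $|x-y|\le1$ and $x_1\le0$. Then $x+\Lambda_1\leftrightarrow x+\partial\Lambda_n$.

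So in this case $\{O^+\in A\}\cap R$ is contained in the union $J$ of the translates of $A$ by vectors $|x|\le15r$. The Harris inequality gives $\pi_k\Delta_{z,k}\le\pi_kF^+\le\mathbf P(J)$. Also $\mathbb P(J)\le Cr^d\theta_n$.

The two cases and Lemma 6(a) give
$$\mathbb E\sum\nolimits'_z\Delta_{z,k}\le C\pi_k^{-1}r_k^{2d}(\theta_n'+\theta_n).$$
By (5) and (7),
$$\sum_z\mathrm{Inf}_z\le C(\theta_n'+\theta_n). \tag{8}$$

**Revealment.** To *examine* $x$, query $Z$ on $x+\Lambda_{r_1},x+\Lambda_{r_2},\dots$ until $k(x)$ is found. By (L1), this determines $O\cap(x+\Lambda_1)$.

Choose $m$ uniformly in $\{1,\dots,n\}$ and examine all $x$ with $|x|=m$. Then repeatedly examine any $x\in\Lambda_n\cap\mathbb Z^d$ such that $x+\Lambda_1$ is joined to $\partial\Lambda_m$ by the part of $O$ already determined. This determines $A$.

If $x$ is examined and $k(x)=k$, then the corresponding box $Q$ is joined to $\partial\Lambda_m$ in $O^+$. The quenched probability of this last event is exterior. By (4) and a union bound,
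$$\mathbb P(x\text{ is examined},\,k(x)=k\mid m)\le\varepsilon_k\sum_{y\in\mathbb Z^d:\,|y-x|\le7r_k}\theta_{|\,|y|-m\,|}.$$
The average over $m$ is at most $C\varepsilon_kr_k^d\Theta_n/n$. Such an examination queries only sites within distance $10r_k$ of $x$. Therefore
$$\delta_z\le C\sum_k\varepsilon_kr_k^{2d}\,\Theta_n/n\le C\Theta_n/n.$$

**Conclusion.** Fix $0<\lambda_0<\lambda_c$ and $\lambda_1>\lambda_0$. On $[\lambda_0,\lambda_1]$ we have $1-\theta_n\ge\mathbb P(O\cap\Lambda_1=\varnothing)\ge c$. So (6) and (8) yield
$$\theta_n'+\theta_n\ge c\,\frac n{\Theta_n}\theta_n.$$
The functions $f_n=c^{-1}e^\lambda\theta_n$ therefore satisfy $f_n'\ge nf_n/\sum_{j<n}f_j$.

For any bounded convergent sequence of increasing differentiable functions satisfying this inequality, [DRT1, Lemma 3.1] gives $\lambda_*\in[\lambda_0,\lambda_1]$ with two properties. For $\lambda<\lambda_*$, $f_n(\lambda)$ decays exponentially. For $\lambda>\lambda_*$, $\lim f_n(\lambda)\ge\lambda-\lambda_*$. Necessarily $\lambda_*=\min(\lambda_c,\lambda_1)$, and Theorem 2 follows. ∎

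## 5. Proof of Theorem 4

Let $d=2$, and let $A$ be the occupied crossing event for $(D,S,T)$. A ring near $\partial D$ may leave $D$, so it cannot always be used to complete a crossing. The next lemma controls this effect.

For given $k$, call $z$ *regular* if $B=z+\Lambda_{7r}$ contains no endpoint of the four arcs and does not meet two opposite sides of $D$. Then $B\cap\partial D$ is connected or empty, so $B$ meets at most one arc. There are at most $Cr^2$ irregular sites. For regular $z$, define
$$J_z=\{O\notin A,\text{ but }S\text{ and }T\text{ are joined in }O\cap(D\cup B)\}.$$

**Lemma 8.** *For regular $z$, on $\mathcal G(z,k)$, the hypotheses of Lemma 7 hold with $J=J_z$. Moreover,*
$$\sum_{z\text{ regular}}\mathbf P(J_z)\le Cr^2\,\mathbf P(A^c).$$

*Proof.* On $E$, an occupied path either lies inside $Q$ or lies in $O^-$. Since $Q$ does not meet both $S$ and $T$, condition (i) holds.

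For (ii), assume $R$. Let $\Gamma^*$ be the union of a ring and all grains of $\eta$ meeting $\partial Q$. It is a path-connected subset of $O\cap B$. Take a path in $O^+\cap D$ from $S$ to $T$. We may assume that it meets $Q$.

An endpoint outside $Q$ is joined to $\Gamma^*$ by an occupied part of the path. At least one endpoint is outside $Q$, so $\Gamma^*$ meets $D$. Suppose that the other endpoint lies in $Q$, say in $Q\cap S$. By the projection property, $\Gamma^*$ is not contained in the interior of $D$. Hence it meets $B\cap\partial D\subset S$. In all cases $S$ and $T$ are joined in $O\cap(D\cup B)$, which proves (ii).

For the sum, work on $A^c$. Fix a vacant path in $D$ from $U$ to $U'$ that meets $U\cup U'$ only at its endpoints $x,x'$. Suppose that $J_z$ occurs. Apply the nearest-point projection onto $D$ to the occupied path given by $J_z$. The result is a path in $D$ from $S$ to $T$, contained in $O\cup(B\cap\partial D)$.

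If $B\cap\partial D$ were empty or contained in $S$ or $T$, a subpath would realise $A$. Thus $B\cap\partial D\subset U\cup U'$. The projected path must meet the vacant path, and can do so only at $x$ or $x'$. Hence $B$ contains $x$ or $x'$. So at most $2(15r)^2$ of the events $J_z$ occur. ∎

**Proof of (1).** Let
$$u(t)=\sqrt{1+\log(1/t)},\qquad\psi(t)=t\,u(t),\qquad 0<t\le1.$$
Then $\psi$ is increasing, $|u'|=1/(2\psi)$, and $\psi(at)\ge a\psi(t)$ for $0<a\le1$.

Let $G=\mathbf P(A^c)$, and let $G^z$ be its value after resampling $Y_z$. Since $G\ge e^{-\lambda\mu([D])}$, we have $u(G)\in L^2$. The Efron–Stein inequality gives
$$\operatorname{Var}u(G)\le\sum_k\sum_z\mathbb E\big[(u(G)-u(G^z))^2;\,k(z)=k\big]. \tag{9}$$
On $\mathcal G(z,k)$, put $\bar G=1-F^-$. This variable is exterior and is at least $\max(G,G^z)$.

*Regular sites.* By condition (i), $G\ge\mathbf P(E)\bar G\ge\pi_k\bar G$, and the same holds for $G^z$. Also $|G-G^z|\le\Delta_{z,k}$. Hence
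$$|u(G)-u(G^z)|\le\frac{\Delta_{z,k}}{\pi_k\psi(\bar G)}.$$
The right side is exterior, so (4) applies. After applying it, we use $\psi(\bar G)\ge\psi(G)$. The regular sites at scale $k$ thus contribute at most
$$\frac{\varepsilon_k}{\pi_k^2}\;\mathbb E\bigg[\frac1{\psi(G)^2}\sum\nolimits'_{z\text{ regular}}\Delta_{z,k}^2\bigg].$$
By Lemmas 6(b), 7 and 8,
$$\sum\nolimits'_{z\text{ regular}}\Delta_{z,k}^2\le\frac2{\pi_k^2}\sum\nolimits'_{z\text{ regular}}\big(c_z^2+\mathbf P(J_z)^2\big)\le\frac{Cr_k^4}{\pi_k^2}\,\psi(G)^2.$$
The factors $\psi(G)^2$ cancel, and the contribution is at most $C\varepsilon_kr_k^4\pi_k^{-4}$.

*Irregular sites.* Requiring that no grain meets $Q$ gives $G\ge e^{-\lambda\mu([B])}\bar G$. The same holds for the resampled environment $\mu^z$. Therefore
$$(u(G)-u(G^z))^2\le|\log G-\log G^z|\le\lambda\big(\mu([B])+\mu^z([B])\big).$$
By Cauchy–Schwarz, each of the at most $Cr_k^2$ irregular sites contributes at most $C\sqrt{\varepsilon_k}\,r_k^2$.

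Both contributions are summable in $k$ by (5). This proves (1).

**Proof of (2).** If $\mathbb EG\ge\varepsilon$, then $\mathbb P(G\ge\varepsilon/2)\ge\varepsilon/2$. By (1) and Chebyshev's inequality, $\mathbb Eu(G)\le C_\varepsilon$. Markov's inequality then gives
$$\mathbb P\big(G\ge e^{-(C_\varepsilon/t)^2}\big)\ge1-t\qquad(0<t<1). \tag{10}$$
Take $t=1/(2m)$. With probability at least $1/2$, this bound holds for all $m$ events. The quenched Harris inequality gives (2) with $\delta=\frac12\exp(-4m^3C_\varepsilon^2)$. ∎

## 6. A Russo–Seymour–Welsh theorem

In Sections 6 and 7 we make the assumptions of Theorem 3. Let $\sigma\in\{o,v\}$ be a *colour*, occupied or vacant. For integers $1\le w\le n$, define the following crossing events.

* $H^\sigma(n)$: a $\sigma$-path crosses $[0,3n]\times[0,n]$ from left to right.
* $W^\sigma(n,w)$: a $\sigma$-path in $[0,n]\times[-2n,2n]$ joins the *windows* $\{0\}\times[-w,w]$ and $\{n\}\times[-w,w]$.
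* $V^\sigma(n,w)$: a $\sigma$-path in $[0,n]\times[-3n,3n]$ joins $\{0\}\times[w,3n]$ to $\{0\}\times[-3n,-w]$. We call it an *arch over* $[-w,w]$.

**Proposition 9.** *Fix $\lambda>0$. If $\limsup_n\mathbb P(H^o(n))<1$, then $\liminf_n\mathbb P(H^v(n))>0$.*

A *copy* of an event is its image under a symmetry of $\mathbb Z^2$. We use three deterministic facts, valid for either colour.

**(G1)** Boundedly many copies of the long crossing of a $2n\times n$ rectangle force a circuit in $\mathbb A_n$. They also force $H^\sigma(n')$ whenever $n'\geq n$ and $n'/n$ is bounded. This is the usual gluing of rectangles.

**(G2)** Boundedly many copies of $W^\sigma(n,w)$, $W^\sigma(2n,w)$ and $V^\sigma(n,w)$ force $H^\sigma(8n)$.

To see this, place windows at the points $(in,0)$, with an arch on each side of each window. Place a window-to-window path from $i$ to $i+1$, and another from $i$ to $i+2$. Any two of these paths that reach a window from the same side meet the arch on that side. Thus the paths
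$$0\to2,\quad2\to1,\quad1\to3,\quad3\to2,\quad\dots$$
are successively connected within $\mathbb R\times[-4n,4n]$.

**(G3)** Two arches in a half-plane over intersecting intervals contain an arch over the union of the intervals. Indeed, either their pairs of feet are nested, or the arches meet.

To treat both colours at once, fix a nonprincipal ultrafilter on $\mathbb N$ and take limits along it. We consider sequences of crossing events with bounded aspect ratios, and suppress the index. Call a vacant sequence *firm* if its limiting probability is positive. Call an occupied sequence *firm* if its limiting probability is $1$. Exactly one of a crossing event and its complement is firm. Moreover, for crossing events of one colour:

* **(P1)** An event containing the intersection of boundedly many firm events is firm.
* **(P2)** If a firm event is contained in the union of boundedly many events, one of them is firm.

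For occupied events, (P1) is a union bound and (P2) follows from (2) by taking complements. For vacant events, (P1) follows from (2) and (P2) is a union bound.

**Lemma 10.** *Let $\sigma'$ be the colour opposite to $\sigma$, and suppose that the complement of $W^{\sigma'}(n,w)$ is firm. Then either $H^\sigma(n)$ is firm, or $V^\sigma(n,w')$ is firm for every $w'\le n$ with $w'/w$ bounded. If $n/w$ is bounded, then $H^\sigma(n)$ is firm.*

*Proof.* The complement asks for a $\sigma$-path in $[0,n]\times[-2n,2n]$ from the part of the boundary above the windows to the part below. Each part consists of three segments. By (P2), the connection between one of the nine pairs of segments is firm.

If this pair includes the top or bottom side, the path contains a long crossing of an $n\times2n$ rectangle. Then $H^\sigma(n)$ is firm by (G1) and (P1).

Otherwise the path is an arch on the left or right side, or a diagonal between these sides. Two mirror-image diagonals meet, and their union contains an arch. So an arch over $[-w,w]$ inside $[0,n]\times[-2n,2n]$ is firm. Translate it vertically by the multiples of $w$ in $[-w',w']$ and apply (G3). This shows that $V^\sigma(n,w')$ is firm.

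Finally, $V^\sigma(n,n)$ implies a long crossing of $[0,n]\times[-n,n]$. This gives the last assertion. ∎

*Proof of Proposition 9.* By assumption, $H^o(n)$ is not firm for any sequence $n\to\infty$.

**Step 1.** *There are $\varepsilon>0$ and $n_0$ such that, for $n\ge n_0$ and $1\le w\le n$,*
$$\mathbb P(W^v(n,w))<\varepsilon\ \Longrightarrow\ 16w\le n\ \text{ and }\ \max\big\{\mathbb P(H^v(2n)),\,\mathbb P(V^v(2n,16w))\big\}\ge\varepsilon. \tag{11}$$

Otherwise, take a sequence of counterexamples with $\varepsilon\to0$ and $n\to\infty$. Then $W^v(n,w)$ is not firm. By Lemma 10, $n/w\to\infty$ and $V^o(n,16w)$ is firm. By (G2), one of $W^o(n,16w)$ and $W^o(2n,16w)$ is not firm.

Apply Lemma 10 again. For $n'=n$ or $n'=2n$, one of $H^v(n')$ and $V^v(n',16w)$ is firm. By (G1) and inclusion, we may take $n'=2n$. This contradicts the choice of the sequence.

We may also assume that $n_0\ge8$, $\varepsilon\le1/2$ and $\varepsilon\le\mathbb P(O\cap\Lambda_8=\varnothing)$. For $n\ge n_0$, define
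$$a(n)=\min\{w\ge1:\mathbb P(W^v(n,w))\ge\varepsilon\}.$$
By (11), $a(n)\le n$. Call $n$ *good* if $\mathbb P(H^v(16n))\ge c_0$. Using (2), (G1) and (G2), choose $c_0>0$ so that $n$ is good in each of two situations:

* $\mathbb P(H^v(2n))\ge\varepsilon$;
* for some $w\le 2n$, each of $W^v(2n,w)$, $W^v(4n,w)$ and $V^v(2n,w)$ has probability at least $\varepsilon$.

**Step 2.** *For every $n\ge n_0$, there is a good scale in $[n,\,n(n/a(n))^2]$.*

Suppose that $n$ is not good. Then $8a(n)\le n$ and $\mathbb P(V^v(2n,8a(n)))\ge\varepsilon$. If $a(n)=1$, this follows from our choice of $\varepsilon$ and $n_0$. If $a(n)\geq2$, apply (11) with $w=a(n)-1$.

Since $n$ is not good, $a(n')>8a(n)$ for some $n'\in\{2n,4n\}$. Thus $a(n')/n'>2a(n)/n$. This ratio never exceeds $1$, so we reach a good scale after at most $\log_2(n/a(n))$ repetitions.

**Step 3.** *There is $C$ such that every large good scale $m$ is followed by a good scale in $[2m,Cm]$.*

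Put $w=16m$ and $N=C_1w$, where the integer $C_1$ will be chosen below. By (G1) and (2), $\mathbb P(\mathrm{Circ}(w))\ge c_1$. Hence $\mathbb P(V^v(n,w))\ge c_1$ for all $n\ge2w$.

If $a(n)>w$ for some $n\in[2w,4N]$, Step 2 gives the required scale. Otherwise, $\mathbb P(W^v(n,w))\ge\varepsilon$ throughout this range. Then (G2), (G1) and (2) give
$$\mathbb P(\mathrm{Circ}(8n))\ge c_2\qquad(2w\le n\le2N),$$
where $c_2$ does not depend on $C_1$ or $m$.

By (3), we can choose $C_1$ so that, with probability at least $1/2$, one of these circuits occurs with $n\le N/8$. Such a circuit implies $V^v(2N,w)$. So $N$ is good.

Steps 2 and 3 give an unbounded sequence of good scales with bounded ratios. The proposition follows from (G1) and (2). ∎

## 7. Proof of Theorem 3

### 7.1 Parts (b) and (c)

**Lemma 11.** *There are $\varepsilon_*>0$ and $n_*$, independent of $\lambda$, with the following property. Suppose that $\mathbb P(H^\sigma(n))>1-\varepsilon_*$ for some $n\ge n_*$. Then, with probability at least $1-Ce^{-cN}$, some $\sigma$-circuit in $\Lambda_N$ surrounds $\Lambda_1$ and lies in an unbounded $\sigma$-component. Here $c$ and $C$ depend only on $n$.*

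*Proof.* Declare $x\in\mathbb Z^2$ open if $\mathcal L_n(nx+\Lambda_{3n})$ holds and both $nx+[0,3n]\times[0,n]$ and $nx+[0,n]\times[0,3n]$ have long $\sigma$-crossings. The crossings of neighbouring open sites are connected. The range of dependence is bounded by an absolute constant. By [LSS], the open sites dominate Bernoulli site percolation with parameter as close to $1$ as we wish. Peierls' argument gives the conclusion. ∎

Crossing probabilities are continuous in $\lambda$. If the hypothesis of Lemma 11 held at $\lambda_c$, it would hold on a neighbourhood of $\lambda_c$. For $\sigma=o$ this would give percolation below $\lambda_c$. For $\sigma=v$ it would exclude percolation just above $\lambda_c$. Therefore
$$\mathbb P_{\lambda_c}(H^\sigma(n))\le1-\varepsilon_*\qquad(n\ge n_*,\ \sigma\in\{o,v\}). \tag{12}$$
By Proposition 9, (G1) and (2), at $\lambda_c$ we have
$$\liminf_n\mathbb P(H^v(n))>0,\qquad\liminf_n\mathbb P(\mathrm{Circ}(n))>0. \tag{13}$$
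Now (3) gives $\theta_n(\lambda_c)\le Cn^{-c}$.

For $\lambda>\lambda_c$, the conclusion of Proposition 9 would likewise imply $\theta(\lambda)=0$, so it fails. Thus Lemma 11 applies with $\sigma=o$. This proves (c), with constants that remain valid at all larger intensities.

Consequently, on $(\lambda_c,\infty)$ the function $\theta$ is a locally uniform limit of continuous functions. It vanishes on $(0,\lambda_c]$. It is right-continuous at $\lambda_c$, being a decreasing limit of continuous increasing functions. This proves (b).

### 7.2 Part (d)

From now on $\lambda=\lambda_c$. Part (d) is a special case of the following statement.

**Proposition 12.** *Fix $\alpha>0$. Let $A$ be an occupied crossing event with $D\subset\Lambda_n$. Suppose that both side lengths of $D$, and $\operatorname{dist}(S,T)$, are at least $\alpha n$. Then $\operatorname{Var}\mathbf P(A)\le Cn^{-c}$.*

*Proof.* Let $n$ be large and put $N_z=\{z+\Lambda_{n^{1/3}}\leftrightarrow z+\partial\Lambda_{n^{2/3}}\}$. We first show that
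$$\mathbb P\big(\mathbf P(N_0)>n^{-c}\big)\le n^{-10}. \tag{14}$$

Fix a small $t>0$. Call $m$ *favourable* if $\mathcal L(m)$ holds and $\mathbf P(\mathrm{Circ}(m))\ge c_t$. By (13), (10) and the Harris inequality, we can choose $c_t>0$ so that each large $m$ is favourable with probability at least $1-t$.

Consider the $J\ge\frac15\log n$ scales $m=4^j$ in $[n^{1/3},n^{2/3}/2]$. By locality, they are favourable independently. At least half are favourable except with probability $2^Jt^{J/2}$, which is at most $n^{-10}$ for small $t$. Circuits at different favourable scales depend on disjoint sets of grains. So in this case $\mathbf P(N_0)\le(1-c_t)^{J/2}$, which proves (14).

Let $\Omega_n$ be the event that $\mathbf P(N_z)\le n^{-c}$ for all $z\in\Lambda_{2n}\cap\mathbb Z^2$. It fails with probability at most $Cn^{-8}$. By Efron–Stein and (4),
$$\operatorname{Var}\mathbf P(A)\le\sum_k\varepsilon_k\,\mathbb E\sum\nolimits'_z\Delta_{z,k}^2. \tag{15}$$
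Only the at most $C(n+r_k)^2$ sites whose box $B$ meets $D$ contribute. Bounding $\Delta_{z,k}$ by $1$, the event $\Omega_n^c$ and the scales with $7r_k>n^{1/3}$ together contribute $O(n^{-6})$.

Now assume $\Omega_n$ and $7r_k\le n^{1/3}$. If $O^+\in A$ but $O^-\notin A$, a path of diameter at least $\alpha n$ meets $B$ and is occupied outside $B$. So $N_z$ occurs. The same holds on $J_z$. Hence $\Delta_{z,k}\le n^{-c}$ and $\mathbf P(J_z)\le n^{-c}$. The irregular sites therefore contribute at most $Cr_k^2n^{-c}$ to the inner sum, and Lemma 8 gives $\sum'_z\mathbf P(J_z)^2\le Cr_k^2n^{-c}$.

Apply Lemma 6(c) with $M=\{x:\operatorname{dist}(x,S)=\tau\}$, where $\tau$ is uniform on $(0,\alpha n)$. If $B$ meets $M$ or is joined to it, then either $M$ meets $z+\Lambda_{n^{2/3}}$ or $N_z$ occurs. Thus
$$\sum\nolimits'_zc_z^2\le Cr_k^2(n^{-1/3}+n^{-c}).$$
After decreasing $c$, Lemma 7 gives $\sum'_z\Delta_{z,k}^2\le C\pi_k^{-2}r_k^2n^{-c}$. Insert this in (15) and use (5). ∎

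### 7.3 Part (a)

The upper bound follows from (13), (G1) and (2). For the lower bound, Proposition 12 and the quenched Harris inequality give
$$\mathbb P\Big(\bigcap_iA_i\Big)\ge\mathbb E\prod_i\mathbf P(A_i)=\prod_i\mathbb P(A_i)+o(1) \tag{16}$$
for boundedly many events as in that proposition. By gluing rectangles, it therefore suffices to prove $\liminf_n\mathbb P(H^o(n))>0$.

Suppose instead that $\mathbb P(H^o(n))\to0$ along a sequence. Fix a small $t>0$ and put $w=\lceil tn\rceil$. For this choice of $w$, the proof of Lemma 10 with $\sigma=o$ uses only events covered by Proposition 12. By (16), properties (P1) and (P2) hold for these events when "firm" means "of positive limiting probability". With this meaning, the last assertion of Lemma 10 shows that $\mathbb P(W^v(n,w))\to1$ along the ultrafilter.

By (13) and (3), we can choose $t$ so small that, for large $n$, a vacant circuit in $\Lambda_{n/2}$ surrounds $\Lambda_w$ with probability at least $1-\varepsilon_*/20$. Place twelve copies of $W^v(n,w)$ end to end, and join them by eleven such circuits. This produces a vacant crossing of $[0,12n]\times[-2n,2n]$. Hence
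$$\lim\mathbb P(H^v(4n))\ge1-\tfrac{11}{20}\varepsilon_*,$$
contradicting (12). ∎

## 8. Finite-range environments

For a finite-range environment, (S1) and (S2) hold for all large $r$, with $\mathcal G_r$ the sure event and $s=5r$. So the locality statements hold and $k(z)=0$.

Conditions (S3) and (S4) were used only to control the resampling of $Y_z$ in (7), (9) and (15). A one-sided estimate replaces them, and no rings are needed.

Let $E$ now be the event that no grain meets $Q$. Put $\chi_z=-1_E$ and $\Delta_z=F-F^-$. Then $\mathbf P(E)\ge c$, and $O=O^-$ on $E$. So for every increasing event and every $z$,
$$c\,\Delta_z\le\mathbf P(E)(F-F^-)=c_z. \tag{17}$$

After resampling $Y_z$, the occupied set still contains $O^-$. In particular $G^z\le G+\Delta_z$. The original and resampled configurations are exchangeable, so
$$\mathrm{Inf}^Y_z\le2\,\mathbb E\Delta_z,\qquad\mathbb E(G-G^z)^2\le2\,\mathbb E\Delta_z^2,\qquad\mathbb E\big(u(G)-u(G^z)\big)^2\le2\,\mathbb E\frac{\Delta_z^2}{\psi(G)^2}.$$
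The last bound uses $|u'|\le1/\psi(G)$ on $[G,1]$.

Combine these three bounds with (17) and with parts (a), (c) and (b) of Lemma 6, respectively. They give (8), Proposition 12 and (1), with no exceptional sites and no terms $J_z$. In particular, (1) holds for every increasing event determined in a bounded set, in every dimension. The remaining arguments are unchanged. ∎

## 9. Delaunay and Voronoi networks

*Proof of Theorem 1.* By scaling, assume that the Poisson process generating the tessellation has intensity one. Let $Y_z$ be its restriction to $z+[-\frac12,\frac12)^d$, translated to the origin. A *cell* is a Delaunay simplex or a Voronoi cell, as appropriate. Put $b=0$ in model 1 and $\varrho=b=0$ in model 2.

Fix $\beta\in(1-1/d,1)$ and choose
$$\max(d-1,\ \beta d+\beta-1)<\kappa<\gamma<\beta d.$$
For large $r$, put $\ell=\lceil\log r\rceil$ and $m=\lceil r^{\beta d}/\ell^d\rceil$. A *tile* is a cube of the grid $\ell\mathbb Z^d$ contained in $\mathbb A=\{3r/2\le|x|\le19r/2\}$. A set is *empty* if it contains no Poisson point. Let $\mathcal G_r$ be the event that:

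* **(T1)** no open ball of radius $r^\beta$ in $\mathbb A$ is empty;
* **(T2)** fewer than $m$ tiles are empty;
* **(T3)** any $m$ tiles together contain at most $3m\ell^d$ points.

There are at most $(Cr)^{dm}=e^{o(m\ell^d)}$ sets of $m$ tiles. A given set is empty, or contains more than $3m\ell^d$ points, with probability at most $2e^{-m\ell^d}$. Together with a covering bound for (T1), this gives $\mathbb P(\mathcal G_r^c)\le e^{-cr^{\beta d}}\le e^{-r^\gamma}$. Assume $\mathcal G_r$ from now on.

**Screening.** By (T1), every empty ball meeting $\{7r/4\le|x|\le9r\}$ has radius less than $r^\beta$. Both tessellations are determined by empty balls. Delaunay simplices are inscribed in them. A point $y$ lies in the Voronoi cell of $p$ exactly when $p$ is on the boundary of the largest empty ball centred at $y$.

It follows that cells meeting $\{15r/8\le|x|\le17r/2\}$ have diameter at most $2r^\beta$. It also follows that points in $\Lambda_{r+1}$ do not affect cells meeting $\{|x|\ge15r/8\}$, and that points outside $\Lambda_{10r}$ do not affect cells meeting $\Lambda_{17r/2}$. This proves (S2), and proves (S1) for every $s\in[4r,6r]$.

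**Large cells.** Consider the cells meeting $\{3r\le|x|\le7r\}$. Call such a cell *large* if its diameter exceeds $10d\ell$. Call an empty ball near this annulus *big* if its radius is at least $2\sqrt d\,\ell$. Every point in the closure of a big ball is within distance $C\ell$ of an empty tile.

A large Delaunay cell lies in the closure of a big ball. The nucleus of a large Voronoi cell lies on the boundary of a big ball. Each point of that cell, and each nucleus of an adjacent cell, is either within $C\ell$ of this nucleus or in the closure of a big ball. Thus all large cells, and all the nuclei just mentioned, lie within $C\ell$ of empty tiles.

By (T2), these cells and nuclei are covered by at most $Cm$ tiles. These tiles have total volume at most $Cr^{\beta d}$. By (T3), they contain at most $Cr^{\beta d}$ Poisson points.

If $d=2$, the Delaunay graph is planar, and Voronoi edges are dual to Delaunay edges. So the large cells have at most $Cr^{2\beta}$ edges in total. Similarly, all the cells under consideration have at most $Cr^2$ edges. The total length of these edges is therefore at most $C(\ell r^2+r^{3\beta})$.

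**The choice of $s$.** For an integer $s\in[4r,6r]$, let $\mathcal C_s$ be the set of cells within distance $\varrho+b$ of $\partial\Lambda_s$. Let $v_s$ be the volume of the $(b+1)$-neighbourhood of their union. If $d=2$, let $e_s$ be the number of their edges, and let $l_s$ be the length of $\mathcal N$ within distance $\varrho$ of $\partial\Lambda_s$. If $d\geq3$, put $e_s=l_s=0$.

A large cell in $\mathcal C_s$ lies within $Cr^\beta$ of $\partial\Lambda_s$. Any other cell in $\mathcal C_s$ lies within $C\ell$ of it. The preceding bounds give
$$\sum_s(v_s+e_s+l_s)\le C\big(\ell r^d+r^{\beta d+\beta}\big).$$
Hence some $s$ satisfies $v_s+e_s+l_s\le r^\kappa$, and we choose the smallest. In the three models, $\mu([\partial\Lambda_s])$ is at most $l_s$, $e_s$ and $Cr^{d-1}$, respectively. This proves (S3).

**Rings.** Let $\mathcal N_s$ be the closed $b$-neighbourhood of the union of the edges of the cells in $\mathcal C_s$. The union of these cells is connected, intersecting cells share a vertex, and the edge graph of each cell is connected. So $\mathcal N_s$ is connected. Its convex hull contains $\partial\Lambda_s$, so it has the projection property.

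In model 2, the $e_s$ edges form a ring. They are all present with probability $(1-e^{-\lambda})^{e_s}$.

In models 1 and 3, every possible grain meeting $\partial\Lambda_s$ has its centre in $\mathcal N_s$. Put $a=\min(\varrho,1)/3$ and take a maximal $a$-separated subset of $\mathcal N_s$. It has at most $Cv_s$ points. The ball of radius $a$ around each of them carries centres with intensity at least $c\lambda$. By the Harris inequality, all these balls contain a centre with probability at least $(1-e^{-c\lambda})^{Cv_s}$. The corresponding grains cover $\mathcal N_s$, and each of them meets it. So they form a ring. This proves (S4).

**Moments.** In model 3, $\mu([\Lambda_1])$ is bounded. In models 1 and 2, on $\mathcal G_r$ we have $\mu([x+\Lambda_1])\le Cr^3$ for $|x|=5r$. By stationarity, $\mu([\Lambda_1])$ has moments of all orders.

**Finiteness of $\lambda_c$.** Call $x\in r\mathbb Z^d$ good if $\mathcal G_r(x)$ holds and $O$ covers the edges of all cells meeting $x+\Lambda_r$. On $\mathcal G_r(x)$ these cells lie in $x+\Lambda_{2r}$, so the events have bounded range of dependence. Their probability is close to one if $r$ is large and then $\lambda$ is large. The edges belonging to neighbouring good blocks form a connected set. By [LSS], $\lambda_c<\infty$. ∎

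*Proof of Corollary 5.* Consider bond percolation with parameter $p$ on the Delaunay graph. Its unbounded vacant components correspond to the infinite clusters of the dual percolation, which has parameter $1-p$ on the Voronoi graph. For $p>p_c$ there are none, by Theorem 3(c). For $p<p_c$, Theorem 2 gives $\mathbb P(H^v(n))\to1$, so there is one by Lemma 11. ∎
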